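\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\newcommand{\topic}[1]{\medskip\noindent{\bf$\bullet$ #1. }}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\V}{\hat V}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\h}{\mathfrak h}
\newcommand{\ind}{\mathbf 1}
\newcommand{\HS}{{\rm HS}}
\newcommand{\op}{{\rm op}}
\newcommand{\ud}{\,\mathrm d}

\title{Long-time validity of the quantum Lenard--Balescu correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

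\begin{abstract}
We study a homogeneous quantum gas with Boltzmann statistics, at density $\mu\gg1$ and with coupling $1/\mu$. Its kinetic time is of order $\mu$. Le Bihan identified the rate of change of the velocity distribution with the quantum Lenard--Balescu operator of the initial datum, for sub-logarithmic times and under a smallness condition. We prove this for every Penrose-stable Schwartz datum, pointwise in time and with an explicit error, in boxes of polynomial size. The result holds up to time $\mu^{1/3-\delta}$ for all Schwartz potentials. For potentials of mean zero it holds up to time $\mu^{1-\delta}$, and up to $\mu/(\log\mu)^A$ if the tails are stretched exponentials. The exponent $1$ is optimal. The proof recovers ordered quantum moments from a classical Gaussian model by polynomial interpolation, and bounds that model by matrix concentration.
\end{abstract}

\maketitle
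\tableofcontents

\section{Introduction}

\subsection{General presentation}
Let $d\ge2$ and $\hbar>0$ be fixed. We place $N$ particles in the torus $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$, and write $\mu=NL^{-d}$ for the density and $\mathbb Z^d_L=\frac{2\pi}L\mathbb Z^d$ for the dual lattice. The density matrix solves
\begin{equation}\label{eq:vN}
i\hbar\partial_tF_N=[H_N,F_N],\qquad H_N=-\frac{\hbar^2}2\sum_j\Delta_j+\frac1\mu\sum_{j<l}V_L(x_j-x_l),
\end{equation}
where $V_L$ is the periodization of a potential $V$. The particles are initially independent and uniformly distributed in space, with velocity profile $\Phi_0$:
\[
F_N(0)=F_0^{\otimes N},\qquad F_0=\Phi_0(-i\hbar\nabla)/\tr\Phi_0(-i\hbar\nabla).
\]
We are interested in the law $\Phi_N(t)$ of the velocity of one particle,
\[
\langle\Phi_N(t),\psi\rangle:=\tr\big(F_N(t)\,\psi(-i\hbar\nabla_1)\big).
\]

\topic{The effective equation}
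The state $F_0$ is stationary for the Hartree flow. Collisions are expected to change $\Phi_N$ on the time scale $\mu$, according to the quantum Lenard--Balescu equation. Put $\hat V(k)=\int Ve^{-ik\cdot x}\ud x$ and $\omega_k(v)=\hbar k\cdot v+\hbar^2|k|^2/2$. The dielectric function of $\Phi_0$ is
\begin{equation}\label{eq:eps}
\e(k,\omega)=1+\V(k)\int\frac{\Phi_0(v)-\Phi_0(v+\hbar k)}{\omega_k(v)-\omega}\ud v\qquad(k\neq0,\ \Im\omega<0),
\end{equation}
extended by continuity to real $\omega$. The collision operator is
\begin{multline}\label{eq:Q}
Q^\hbar_{LB}(\Phi_0)(v_1)=\frac{2\pi}{\hbar^2}\iint\frac{\V(k)^2\,\delta_{k\cdot(v_2-v_1-\hbar k)}}{|\e(k,\omega_k(v_1))|^2}\\
\times\big(\Phi_0(v_1+\hbar k)\Phi_0(v_2-\hbar k)-\Phi_0(v_1)\Phi_0(v_2)\big)\frac{\ud k\ud v_2}{(2\pi)^d}.
\end{multline}
The sign in \eqref{eq:eps} and the golden-rule factor $2\pi$ are the ones produced by Section \ref{sec:coll}. They differ from those displayed in the introduction of \cite{LB}.

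\topic{Previous results}
The closest work is \cite[Theorem 1]{LB}. It gives the weak convergence of $\mu\partial_t\Phi_N$ to $Q^\hbar_{LB}(\Phi_0)$ on time scales at most $(\log N)^{1-\delta}$, under a smallness condition on $(V,\Phi_0)$. Its proof uses the cumulant bounds of Paul, Pulvirenti and Simonella \cite{PPS}, which grow exponentially in time, and its large-box error has size $e^{Ct}/L$. We know of no later improvement for this model. Quantum collision terms have been obtained in other regimes, near a condensate \cite{CH} and near a Fermi ball \cite{CC}. Equilibrium time correlations of lattice fermions are treated at short kinetic times in \cite{MNST}.

\topic{Classical particles}
For Newtonian dynamics away from equilibrium, Duerinckx \cite{D} also reaches sub-logarithmic times. For a tagged particle in a gas at equilibrium, Duerinckx and Saint-Raymond \cite{DS} reach $t\sim\mu^r$ with $r<1/18$. The kinetic time has been attained in two simplified linear problems: a truncated hierarchy with added diffusion \cite{DLB}, and a tagged particle in a free gas \cite{BLB}.

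\begin{notation}
Constants $C$ may depend on $d,\hbar,V,\Phi_0,\psi,\delta$. Exponents denoted by $c$ depend on $d$ only. Both can change from line to line. An exponent $-\infty$ means that the bound holds with every negative power, and \emph{negligible} means $O(\mu^{-\infty})$. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|_\op$, $\|\cdot\|_\HS$ and $\|\cdot\|_{\tr}$.
\end{notation}

\subsection{Statement of the results}

\begin{assumption}\label{ass}
The potential $V$ is a real, even Schwartz function, and $\Phi_0$ is a Schwartz probability density. They satisfy the Penrose condition
\[
\inf\{|\e(k,\omega)|:\ k\neq0,\ \Im\omega\le0\}>0 .
\]
\end{assumption}

By \eqref{eq:K} below, $|\e-1|\le|\V(k)|\int_0^\infty s|\hat\Phi_0(sk/|k|)|\ud s$. The Penrose condition therefore holds for any $\Phi_0$ once $\|\V\|_\infty$ is small enough.

\begin{theorem}\label{thm}
Suppose that Assumption \ref{ass} holds. Set $\theta=1$ if $\int V=0$, and $\theta=3$ otherwise. Fix $\delta\in(0,1)$ and a real function $\psi\in C_b^\infty(\mathbb R^d)$. There is a constant $C$ such that the following holds whenever
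\[
\mu\ge C,\qquad C\le L\le\mu^{1/\delta},\qquad 0\le t\le L^{1-\delta}.
\]
\begin{enumerate}
\item[(i)] If $t^\theta\le\mu^{1-\delta}$, then
\begin{equation}\label{eq:main}
\Big|\mu\frac{\ud}{\ud t}\langle\Phi_N(t),\psi\rangle-\int\psi\,Q^\hbar_{LB}(\Phi_0)\Big|\le\frac C{1+t}+C\mu^{-\delta/4}.
\end{equation}
\item[(ii)] Suppose also that $|\V(k)|+\Phi_0(k)=O(e^{-|k|^\sigma})$ for some $\sigma\in(0,1]$. There is $A=A(d,\sigma)$ such that \eqref{eq:main} holds for $t^\theta\le\mu(\log\mu)^{-A}$, with $1/\log\mu$ in place of $\mu^{-\delta/4}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The choice $L\simeq\mu^{1/\theta}$ gives times up to $N^{(1-\delta)/(d+\theta)}$. The constant is uniform for $\psi$ in bounded subsets of $C_b^\infty$. Hence the weak-in-time formulation of \cite{LB} follows on these time scales by dominated convergence.
\end{remark}

\begin{remark}
When $t\to\infty$ within the allowed range, integration of \eqref{eq:main} gives
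\[
\langle\Phi_N(t)-\Phi_N(0),\psi\rangle=\frac t\mu\Big(\int\psi\,Q^\hbar_{LB}(\Phi_0)+o(1)\Big).
\]
The left side is bounded. If the integral is nonzero, this formula must fail for $t\gg\mu$. For $\int V=0$, the range in (ii) is thus optimal up to the logarithm.
\end{remark}

\begin{remark}
We do not reach $t\simeq\mu$, where $\Phi_0$ has to be replaced by the solution of the kinetic equation. The exponent $1/3$ for $\int V\ne0$ comes from a crude treatment of small wave numbers, and we do not expect it to be sharp. We also ask for more regularity and decay of $\Phi_0$ than \cite{LB}, and our constants are not uniform in $\hbar$.
\end{remark}

\topic{Ideas of the proof}
We work with the operator-valued empirical measure, as in Golse and Paul \cite{GP}, and expand it in powers of its initial fluctuation. High-order expansions followed by a stability estimate were used to approach the kinetic time in wave turbulence \cite{CG,DH}. Here the order $M$ of the expansion is very large, slightly larger than $t$. There are three steps.

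First, we replace the initial fluctuation by classical Wishart-type matrices of rank at most $q\simeq M$. Translation invariance makes each term of the self-consistent field centred. Its size is then controlled by its gradient, through the Maurey--Pisier inequality \cite{P} and the noncommutative Khintchine inequality, and this closes an induction on the order. The use of the Khintchine inequality on a Dyson series is due to Black, Drogin and Hern\'andez \cite{BDH}, who consider an external random potential. The Hilbert--Schmidt Strichartz bound and the inversion of the linear response are finite-volume versions of tools used by Lewin and Sabin \cite{LS}.

Second, the Gaussian moments are polynomials in $1/q$ and in a parameter which records the order of the factors. The quantum moments are given by some of their coefficients. Interpolation then gains a factor $(M/\mu)^{1/2}$ per order. This use of polynomial dependence on an inverse dimension is inspired by \cite{CGTH}.

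Third, the expansion is accurate to order $4^{-M}$. A crude Gr\"onwall estimate, with a rate nearly independent of the volume, is therefore enough to compare it with the true dynamics.

These steps occupy Sections \ref{sec:exp} and \ref{sec:stab}. Section \ref{sec:coll} computes the leading term, following Klimontovich's fluctuation approach.

\section{Reduction to a finite-dimensional system}

\subsection{Choice of the parameters}
The substitution $(x,t,L,\mu,V)\to(x/\hbar,t/\hbar,L/\hbar,\hbar^d\mu,\hbar^dV(\hbar\,\cdot))$ reduces the problem to $\hbar=1$. Let $T$ be the maximum of $1$ and the time at which \eqref{eq:main} is to be proved. From now on $\mu$ and $L$ are large, $T\le L^{1-\delta/2}$ and $N\le\mu^C$.

We set $P=\lceil\mu^{\epsilon}\rceil$ in case (i), with $\epsilon>0$ small, and $P=\lceil(\log\mu)^{2/\sigma}\rceil$ in case (ii). In both cases $C\log\mu\le P$, and $2^{-P}$ is negligible, as are the tails of $\V$ and $\Phi_0$ outside the ball of radius $P$. Define
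\begin{equation}\label{eq:param}
\Theta=T^{(\theta-1)/2},\qquad M=\lceil P^{c_1}T\rceil,\qquad\eta=P^{c_2}\Theta\sqrt{M/\mu}.
\end{equation}
The exponents $c_1,c_2\ge2$ depend only on $d$. They are fixed, independently of each other, in Propositions \ref{prop:stab} and \ref{prop:words} respectively. We shall prove that
\begin{equation}\label{eq:goal}
\text{the left side of \eqref{eq:main} is at most }\ \frac C{1+t}+P^c\eta .
\end{equation}
Since $P^c\eta\le P^{c'}(T^\theta/\mu)^{1/2}$, the theorem follows by taking $\epsilon$ small, or $A$ large. With this choice we also have $\eta\le1/32$ and $4M\le\mu$.

\subsection{The formal expansion}
Choose $R\in\frac{2\pi}L\mathbb N$ with $P^3\le R\le2P^3$, and set
\[
\mathbb B=\{p\in\mathbb Z_L^d:|p|_\infty\le R\},\qquad\mathbb K=\{k\in\mathbb Z_L^d:0<|k|\le P\}.
\]
Let $\h\subset L^2(\mathbb T_L)$ be the span of the plane waves $|p\rangle$, $p\in\mathbb B$. Its dimension is $D=n_0^d$ with $n_0=1+RL/\pi$, so $L^d\le D\le P^cL^d$. We identify $\mathbb B$ with the group $(\mathbb Z/n_0\mathbb Z)^d$, write $\oplus$ for its addition, and define unitaries by $e_k|p\rangle=|p\oplus k\rangle$.

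Let $\mathbb X=(\frac L{n_0}\mathbb Z/L\mathbb Z)^d$. The vectors $|x\rangle=D^{-1/2}\sum_pe^{-ip\cdot x}|p\rangle$, $x\in\mathbb X$, form an orthonormal basis, and $e_k|x\rangle=e^{ik\cdot x}|x\rangle$. For an operator $O$ on $\h$ we write
\[
E_{xy}=|x\rangle\langle y|,\qquad|O|_1=\sum_{x,y}|\langle x|O|y\rangle|,\qquad O(t)=e^{ith_0}Oe^{-ith_0},\qquad h_0=|p|^2/2 .
\]
We call $O$ \emph{off-diagonal} if $\langle p|O|p\rangle=0$ for all $p$.

Let $f(p)$ be the multiple of $\Phi_0(p)\ind_{|p|\le P}$ such that $L^{-d}\sum_pf(p)=1$. It is also viewed as an operator on $\h$. With $\kappa_k=\max(|k|,1/T)$ we have
\begin{equation}\label{eq:IR}
|\V(k)|\le C\Theta\kappa_k,\qquad|f(p)-f(p\oplus k)|\le C\kappa_k\qquad(k\in\mathbb K).
\end{equation}
The first bound is the only place where the mean of $V$ matters.

Put $\Omega=((L^{-d}f)^{1/2})^{\otimes N}$. We regard it as a unit vector in the space of Hilbert--Schmidt operators, on which $N$-body operators act by left multiplication. Since $\|F_N(0)-\Omega^2\|_{\tr}$ is negligible, and $\mu\partial_t\langle\Phi_N,\psi\rangle$ is the expectation of an operator of norm at most $\mu^C$, we may suppose that $F_N(0)=\Omega^2$.

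On $\h^{\otimes N}$ we introduce the empirical measure, its fluctuation and the local densities,
\[
\Gamma(O)=\frac1\mu\sum_{j=1}^NO_j,\qquad\xi(O)=\Gamma(O)-\tr(fO),\qquad\varrho_x=\Gamma(E_{xx}).
\]
The $\varrho_x$ are nonnegative and commute. The truncated interaction is
\[
\mathcal E(\varrho)=\frac\mu2\sum_{x,y}U(x-y)\varrho_x\varrho_y=\frac\mu{2L^d}\sum_{k\in\mathbb K}\V(k)\Gamma(e_{-k})\Gamma(e_k),\qquad U(x)=\frac1{L^d}\sum_{k\in\mathbb K}\V(k)e^{ik\cdot x}.
\]
Up to a negligible error, $U=V_L-L^{-d}\V(0)$. Thus $\|U\|_{\ell^1(\mathbb X)}\le P^c$. Note also that $\sum_xU(x)=0$.

The operator $\Gamma(E_{xy})$ moves one particle from $y$ to $x$. Hence $[\mathcal E,\Gamma(E_{xy})]=Z_{xy}\Gamma(E_{xy})$, where
\begin{equation}\label{eq:Z}
\begin{split}
Z_{xy}(\varrho)&=\mathcal E(\varrho)-\mathcal E\big(\varrho-\mu^{-1}(\ind_x-\ind_y)\big)\\
&=\sum_z\big(U(x-z)-U(y-z)\big)\varrho_z+\frac{U(x-y)-U(0)}\mu .
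\end{split}
\end{equation}
We expand the resulting Heisenberg equation, giving order one to $\xi$ and order two to $1/\mu$. Set $\Gamma^{(0)}_t(O)=\tr(fO)$. For $n\ge1$, define linear maps $\Gamma^{(n)}_t$ by $\Gamma_0^{(n)}=\ind_{n=1}\xi$ and
\begin{gather}
\partial_t\Gamma^{(n)}_t(E_{xy})=\Gamma^{(n)}_t(i[h_0,E_{xy}])+i\sum_{j=1}^nZ^{(j)}_{xy}\,\Gamma^{(n-j)}_t(E_{xy}),\label{eq:hier}\\
Z^{(j)}_{xy}=\sum_z\big(U(x-z)-U(y-z)\big)\Gamma^{(j)}_t(E_{zz})+\ind_{j=2}\frac{U(x-y)-U(0)}\mu.\nonumber
\end{gather}
In Fourier variables, with $\Gamma^{(-1)}=0$ and $\mathcal DO=iL^{-d}\sum_{k\in\mathbb K}\V(k)(e_kOe_{-k}-O)$, this reads
\begin{multline}\label{eq:hierF}
\partial_t\Gamma^{(n)}_t(O)=\Gamma^{(n)}_t(i[h_0,O])+\frac1\mu\Gamma^{(n-2)}_t(\mathcal DO)\\
+\sum_{j=1}^n\frac1{L^d}\sum_{k\in\mathbb K}\V(k)\,\Gamma^{(j)}_t(e_k)\,\Gamma^{(n-j)}_t(i[e_{-k},O]).
\end{multline}

\subsection{Bound of the linear response}
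The term $j=n$ in \eqref{eq:hierF} leads to Volterra equations, with the kernels
\begin{equation}\label{eq:K}
\begin{split}
K^L_k(t)&=-i\V(k)L^{-d}\sum_p\big(f(p)-f(p+k)\big)e^{it\omega_k(p)},\\
K_k(t)&=-i\V(k)\int\big(\Phi_0(v)-\Phi_0(v+k)\big)e^{it\omega_k(v)}\ud v=2\V(k)\sin\big(\tfrac{t|k|^2}2\big)\hat\Phi_0(-tk).
\end{split}
\end{equation}
Below, $K*g(t)=\int_0^tK(t-s)g(s)\ud s$.

\begin{lemma}\label{lem:resp}
The operators $(1+K_k*)^{-1}$ on $L^2(\mathbb R_+)$, $k\neq0$, and $(1+K^L_k*)^{-1}$ on $L^2(0,T)$, $k\in\mathbb K$, have norm at most $C$. Moreover $\|K^L_k\|_{L^2(0,T)}\le C$ and $\|K^L_k-K_k\|_{L^\infty(0,T)}=O(L^{-\infty})$.
\end{lemma}

\begin{proof}
We have $1+\int_0^\infty e^{-i\omega t}K_k(t)\ud t=\e(k,\omega)$. By the Penrose condition and the Paley--Wiener theorem, $1+K_k*$ has a causal inverse on $L^2(\mathbb R_+)$, of norm at most $1/\inf|\e|$. From $|K_k(t)|\le C|\V(k)||k|\langle tk\rangle^{-\infty}$ we get $\|K_k\|_{L^2}\le C$.

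Let $a$ belong to a bounded subset of $C_b^\infty$, and let $|s|\le T$, $|k|\le\frac12L^{\delta/2}$ and $k'\in\{0,k\}$. Since $|sk|\le L/2$, Poisson summation gives
\begin{equation}\label{eq:Poisson}
L^{-d}\sum_pf(p+k')a(p)e^{isk\cdot p}=\int\Phi_0(v+k')a(v)e^{isk\cdot v}\ud v+O(L^{-\infty}).
\end{equation}
For larger $k$ we have $\V(k)=O(L^{-\infty})$. This proves the bound on $K_k^L-K_k$. The remaining claims follow by perturbation.
\end{proof}

\section{Estimation of the expansion}\label{sec:exp}

\subsection{A classical Gaussian model}\label{sec:gauss}
Let $q$ be an integer with $T\le q\le\mu$, and let $\nu\in\mathbb C$ with $|\nu|\le1/q$. Let $G$ be a standard Gaussian vector in a finite-dimensional real Euclidean space. All random variables below are polynomials in $G$. If $Y$ takes values in a Hilbert space, $|\nabla Y|$ denotes the \emph{operator} norm of its differential, and $\|\nabla Y\|_\alpha$ denotes the $L^\alpha$ norm of $|\nabla Y|$. For this purpose matrices carry the Hilbert--Schmidt norm.

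We consider data $\zeta_a=u_a\tilde u_a^*-f$, $a=1,2,\dots$, where the matrices $u_a,\tilde u_a:\mathbb C^q\to\h$ are linear in $G$ and satisfy
\begin{equation}\label{eq:data}
|\nabla u_a|,\ |\nabla\tilde u_a|\le Pq^{-1/2}.
\end{equation}
We also require that their joint law be invariant under simultaneous left multiplication by any translation $e^{ix\cdot p}$, $x\in\mathbb X$.

To each interval $I$ of indices we associate an operator $\gamma^I(t)$ on $\h$. We set $\gamma^\emptyset=f$, $\gamma^{\{a\}}(0)=\zeta_a$, $\gamma^I(0)=0$ if $|I|\ge2$, and
\begin{equation}\label{eq:gamma}
\begin{split}
\partial_t\gamma^I&=-i\sum_J[W^J,\gamma^{I\setminus J}]+\nu\,\mathcal D_t\gamma^{I''},\\
W^J(t)&=L^{-d}\sum_{k\in\mathbb K}\V(k)\tr\big(e_k(t)\gamma^J(t)\big)e_{-k}(t).
\end{split}
\end{equation}
Here $J$ runs over the nonempty initial segments of $I$. The set $I''$ is $I$ without its first two elements, and the last term is absent if $|I|=1$. The map $\mathcal D_t$ is $\mathcal D$ with $e_k(t)$ in place of $e_k$.

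System \eqref{eq:gamma} is the dual of \eqref{eq:hierF} in the interaction picture, and the index $a$ records the position of a factor in a product. By induction on $n$ we obtain the following correspondence:
\begin{equation}\label{eq:dict}
\parbox{0.85\textwidth}{$\tr(O(t)\gamma^{[1,n]}(t))$ is a linear combination of monomials $\nu^s\prod_{a\in\mathcal A}\tr(O_a\zeta_a)$, with $\mathcal A\subset[1,n]$ and $|\mathcal A|+2s=n$. The operator $\Gamma^{(n)}_t(O)$ is the same linear combination of the products $\mu^{-s}\prod_{a\in\mathcal A}\xi(O_a)$, taken in increasing order of $a$.}
\end{equation}
The coefficients and the $O_a$ do not depend on $q$, $\nu$ or the $\zeta_a$.

\begin{prop}\label{prop:gauss}
Let $1\le n=|I|\le q$, $2\le\alpha\le2q/n$ and $t\le T$. Then
\[
\|\tr(O\gamma^I(t))\|_{L^\alpha}\le P^{cn}\Theta^{n-1}\|O\|_{\tr}.
\]
If $O$ is off-diagonal, $\|O\|_{\tr}$ can be replaced by $\sqrt{\alpha/q}\,\|O\|_\HS$.
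\end{prop}

\begin{proof}
The recursion commutes with conjugation by the translations of $\mathbb X$. Hence $\E\gamma^I(t)$ is a function of $p$, and $\tr(O\gamma^I(t))$ is centred whenever $O$ is off-diagonal.

Call a linear map $S$ from a Hilbert space $\mathcal H$ to the operators on $\h$ \emph{admissible} if, for an orthonormal basis $(g_j)$ of $\mathcal H$,
\begin{equation}\label{eq:adm}
\|S(g)\|_\HS\le\|g\|,\qquad\sum_jS(g_j)^*S(g_j)\le q,\qquad\sum_jS(g_j)S(g_j)^*\le q .
\end{equation}
The map $S^\dagger:g\mapsto S(g)^*$, defined on the conjugate space, is then admissible too. So is $g\mapsto gO$ on $\mathbb C$ if $\|O\|_\HS\le1$.

\step1 \emph{A Strichartz estimate.}
Let $\lambda$ denote either the Lebesgue measure on $[0,T]$ or a Dirac mass in $[0,T]$. Let $\mathcal M$ be the set of measures $\phi=\varphi\lambda$ with $|\varphi|\le1$, and put $\mathcal H_\lambda=L^2(\lambda;\ell^2(\mathbb K))$. For functions $\mathfrak m_k(p)$ define
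\[
S_{\phi,\mathfrak m}(g)=L^{-d/2}\sum_{k\in\mathbb K}\kappa_k^{1/2}\int g_k(s)\,e_{-k}(s)\,\mathfrak m_k(p)\,\phi(\mathrm ds),\qquad g\in\mathcal H_\lambda .
\]
We claim that $P^{-c}S_{\phi,\mathfrak m}$ is admissible if $|\mathfrak m|\le1$.

By Parseval's identity, the two sums in \eqref{eq:adm} are at most $TL^{-d}\sum_k\kappa_k\le P^cq$. For the first bound in \eqref{eq:adm}, note that different values of $k$ are orthogonal in the Hilbert--Schmidt product. As $p$ varies, $p\oplus(-k)=p+k'$ for at most $2^d$ vectors $k'$, all with $|k'|\ge|k|$. It is therefore enough to show that
\begin{equation}\label{eq:stri}
\kappa_kL^{-d}\sum_{p\in\mathbb B}\Big|\int h(s)e^{isk'\cdot p}\lambda(\mathrm ds)\Big|^2\le P^c\|h\|^2_{L^2(\lambda)} .
\end{equation}
If $\lambda$ is a Dirac mass, or if $|k|\le1/T$, this is the Cauchy--Schwarz inequality. Otherwise we use
\[
\sum_{l\in\mathbb Z}\Big|\int_0^Th(s)e^{il\vartheta s}\ud s\Big|^2\le\Big(T+\frac{2\pi}\vartheta\Big)\|h\|_{L^2}^2,
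\]
which follows by periodizing $h$ with period $2\pi/\vartheta$. We apply it in the direction of the largest coordinate of $k'$, with $\vartheta=2\pi|k'|_\infty/L$. The constant in \eqref{eq:stri} is then at most $C|k|R^{d-1}(T/L+1/|k|)\le P^c$.

\step2 \emph{Product rules.}
We use two types of random matrices $Y$: operators on $\h$ (\emph{square} type), and maps $\mathbb C^q\to\h$ which are odd in $G$ (\emph{odd} type). Define
\[
[Y]_\alpha=\sqrt q\,\|\nabla Y\|_\alpha\quad\text{(odd type)},\qquad[Y]_\alpha=\sqrt q\,\|\nabla Y\|_\alpha+\big\|\|Y\|_\op\big\|_{L^\alpha}\quad\text{(square type)}.
\]
For admissible $S$, put $\|Y\|_S=\sup_{\|g\|\le1}\|S(g)Y\|_\HS$. In this step all exponents lie in $[2,4q]$, except that $\infty$ is allowed for deterministic matrices, and $1/\alpha=1/\alpha_1+1/\alpha_2$. We first show that
\begin{equation}\label{eq:a}
\big\|\|Y\|_S\big\|_{L^\alpha}\le P[Y]_\alpha .
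\end{equation}
For the square type this follows from $\|Y\|_S\le\|Y\|_\op$. A matrix of odd type is centred. We apply Lemma \ref{lem:conc} to the linear map $\mathsf T(Y)=(g\mapsto S(g)Y)$, where $g$ may be restricted to $(\ker S)^\perp$, of dimension at most $D^2$. We have $\|\mathsf T(Y)\|_\op=\|Y\|_S\le\|Y\|_\HS$. For an orthonormal basis $(Y_l)$ of the matrices $\mathbb C^q\to\h$,
\begin{gather*}
\sum_l\|\mathsf T(Y_l)g\|^2_\HS=q\|S(g)\|_\HS^2\le q\|g\|^2,\\
\sum_l\|\mathsf T(Y_l)^*Y'\|^2=\sum_j\|S(g_j)^*Y'\|_\HS^2\le q\|Y'\|_\HS^2 .
\end{gather*}
The lemma applies with $v=q$ and gives \eqref{eq:a}.

Next let $r$ be $\mathcal H$-valued, centred and even in $G$, and let $X=S(r)$. Lemma \ref{lem:conc} with $\mathsf T=S$ bounds $\|X\|_\op$. Also $|\nabla(XY)|\le\|X\|_\op|\nabla Y|+|\nabla r|\,\|Y\|_S$, and $XY$ has the same type as $Y$. Therefore
\begin{equation}\label{eq:b}
[X]_\alpha\le P\sqrt q\,\|\nabla r\|_\alpha,\qquad[XY]_\alpha\le2P\sqrt q\,\|\nabla r\|_{\alpha_1}[Y]_{\alpha_2}.
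\end{equation}
Using $S^\dagger$, the same bounds hold for $X^*$.

Finally let $Y,Y'$ have the same type, and let $S^\top B$ denote the linear form $g\mapsto\tr(S(g)B)$. By Cauchy--Schwarz, $|\nabla S^\top(YY'^*)|\le|\nabla Y|\,\|Y'\|_{S^\dagger}+\|Y\|_S|\nabla Y'|$. For unit vectors $h,h'$ we have $|\langle h,YY'^*h'\rangle|\le\|hh^*Y\|_\HS\|h'h'^*Y'\|_\HS$. With \eqref{eq:a} and the singular value decomposition of $O$, we obtain
\begin{equation}\label{eq:c}
\begin{split}
\sqrt q\,\|\nabla S^\top(YY'^*)\|_\alpha&\le2P[Y]_{\alpha_1}[Y']_{\alpha_2},\\
\|\tr(OYY'^*)\|_{L^\alpha}&\le P^2\|O\|_{\tr}[Y]_{\alpha_1}[Y']_{\alpha_2}.
\end{split}
\end{equation}

\step3 \emph{Removal of the time ordering.}
Iterating \eqref{eq:gamma} writes $\gamma^I(t)$ as a finite sum of terms
\begin{equation}\label{eq:dyson}
B(t)=\int_{t>s_1>\dots>s_m>0}\mathcal L_1(s_1)\cdots\mathcal L_m(s_m)B_0\ud s .
\end{equation}
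Each term comes from a splitting of $I$ into $\ell\in\{m,m+1\}$ consecutive blocks. Each of the first $m$ blocks $J$ is either a \emph{field block}, with $\mathcal L(s)=-i[W^J(s),\cdot]$, or a block of length two with $\mathcal L(s)=\nu\mathcal D_s$. If $\ell=m$, then $B_0=f$. If $\ell=m+1$, the last block is a singleton $\{a\}$ and $B_0=\zeta_a$.

For $m\ge1$ and $\phi\in\mathcal M$, put $B_\phi=\int\dot B(s)\phi(\mathrm ds)$, so that $B(t)=B_{\ind_{[0,t]}\mathrm ds}$. Let $\chi$ be the continuous function equal to $0$ outside $[0,2T]$, equal to $1$ on $[1/T,T]$, and affine on the two remaining intervals. Then $|\hat\chi(\omega)|\le C\min(T,|\omega|^{-1},T\omega^{-2})$, so $\|\hat\chi\|_{L^1}\le C\log(2T)$. On $[-T,T]$ we have $\ind_{s>0}=\chi+\chi_1$ with $0\le\chi_1\le\ind_{[0,1/T]}$. Consequently
\begin{equation}\label{eq:order}
B(t)=\int\hat\chi(\omega)e^{i\omega t}B_{e^{-i\omega s}\mathrm ds}\frac{\ud\omega}{2\pi}+\int_0^T\chi_1(t-s)B_{\delta_s}\ud s .
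\end{equation}

By a \emph{superposition} we mean an integral against a deterministic complex measure, whose total variation we call its mass. We claim that $B_\phi$ is a superposition, of mass at most $P^{m-1}$, of expressions
\begin{equation}\label{eq:fact}
\mathcal L_1(\phi_1)\cdots\mathcal L_m(\phi_m)B_0,\qquad\phi_j\in\mathcal M,\qquad\mathcal L(\phi):=\int\mathcal L(s)\phi(\mathrm ds).
\end{equation}
This is clear for $m=1$. For $m\geq2$ write $\dot B(s)=\mathcal L_1(s)B'(s)$ and argue by induction. If $\phi$ is a multiple of $\delta_s$, use $B'(s)=B'_{\ind_{[0,s]}\mathrm ds'}$. Otherwise apply \eqref{eq:order} to $B'$. The first part has mass at most $\|\hat\chi\|_{L^1}$. The second is a superposition of the $\mathcal L_1(\delta_s)B'_{\delta_{s'}}$, of mass at most $\iint\chi_1(s-s')\ud s\ud s'\le1$. The claim follows.

\step4 \emph{Estimate of one term.}
For a path $B$ put $r[B]_k(t)=L^{-d/2}\kappa_k^{1/2}\tr(e_k(t)B(t))$. The vector $r^J=r[\gamma^J]$ is centred and even in $G$. Viewing it in each of the spaces $\mathcal H_\lambda$, define
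\[
\beta_n=\Theta^{1-n}\sup_{|J|=n}\ \sup_\lambda\ \sqrt q\,\|\nabla r^J\|_{2q/n}.
\]
We have $\int W^J\mathrm d\phi=S_{\phi,\mathfrak m}(r^J)$ with $\mathfrak m_k=\V(k)/\kappa_k$. Likewise $[\int W^J\mathrm d\phi,f]=S_{\phi,\mathfrak m'}(r^J)$ with $\mathfrak m'_k=\V(k)(f(p)-f(p-k))/\kappa_k$. By \eqref{eq:IR}, $|\mathfrak m|\le C\Theta$ and $|\mathfrak m'|\le C$.

Consider a term with $\ell$ blocks, whose field blocks have lengths $n_1,\dots,n_j$, and put
\[
\Lambda=P^{c\ell}\,\Theta^{n-1}\beta_{n_1}\cdots\beta_{n_j}.
\]
We write \eqref{eq:fact} as a superposition of products $YY'^*$, working from the right.
\begin{itemize}
\item We start from $(Y,Y')=(f,1)$ or $(u_a,\tilde u_a)$. In the latter case both factors are estimated by \eqref{eq:data}, with exponent $4q$.
\item The commutator with $X=\int W^J\mathrm d\phi$ gives $(XY)Y'^*-Y(X^*Y')^*$. By Step 1 and \eqref{eq:b}, with exponent $2q/|J|$, it costs a factor $P^c\Theta^{|J|}\beta_{|J|}$.
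\item The map $\nu\int\mathcal D_s\,\phi(\mathrm ds)$ is a superposition of conjugations by deterministic unitaries, of mass at most $CT/q\le C$. These leave $[Y]_\alpha$ and $[Y']_\alpha$ unchanged.
\end{itemize}
If some block is not a field block, the total power of $\Theta$ is at most $n-1$. If all blocks are field blocks, we start instead from $(Y,Y')=([X,f],1)$, where $X$ is the innermost field. The bound on $\mathfrak m'$ then saves one factor $\Theta$.

In all cases $B_\phi$ is a superposition of products $YY'^*$ for which the integral of $[Y]_{\alpha_1}[Y']_{\alpha_2}$ is at most $\Lambda$, with $1/\alpha_1+1/\alpha_2\le n/2q$. The same holds for the constant path $B=\zeta_a$, which is the case $m=0$.

For a constant path, $r[B]$ equals $S_{\lambda,1}^\top B$ up to $k\mapsto-k$. Hence \eqref{eq:c} gives
\begin{equation}\label{eq:rB}
\sqrt q\,\|\nabla r[B]\|_{2q/n}\le P^c\Lambda\quad\text{in every }\mathcal H_\lambda
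\end{equation}
for the constant paths $B_\phi$. Let us check \eqref{eq:rB} for the path \eqref{eq:dyson} itself. For $\lambda=\delta_t$, take $\phi=\ind_{[0,t]}\mathrm ds$. For the Lebesgue measure, use \eqref{eq:order}. In the first part, the factor $e^{i\omega t}$ is an isometry of $\mathcal H_\lambda$. The second part satisfies the bound $P^c\Lambda/T$ at each fixed time. By Minkowski's inequality, which applies because $2q/n\ge2$, it contributes at most $P^c\Lambda/\sqrt T$.

\step5 \emph{Induction.}
The only term of $\gamma^I$ involving $W^I$ is $-i\int_0^t[W^I(s),f]\ud s$. Its contribution to $r^I_k$ is $-K^L_k*r^I_k$. Hence $(1+K_k^L*)r^I_k$ is the sum of the $r[B]_k$ over all other terms. Lemma \ref{lem:resp} inverts this relation in $L^2(0,T)$. It then gives the bounds at fixed time, through $|K^L_k*g(t)|\le C\|g\|_{L^2(0,T)}$.

A splitting into $\ell$ blocks yields at most $2^\ell$ terms, and the remaining terms with $\ell=1$ have no field block. With $\bar\beta_n=\max(1,\beta_n)$ we conclude that
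\[
\bar\beta_1\le P^c,\qquad\bar\beta_n\le\sum_{\ell\ge2}P^{c\ell}\sum_{n_1+\dots+n_\ell=n}\bar\beta_{n_1}\cdots\bar\beta_{n_\ell}\quad(2\le n\le q).
\]
Unfolding this recursion gives a sum over plane trees with $n$ leaves and no vertex with a single child. Such trees have fewer than $2n$ edges, and there are at most $16^n$ of them. Thus $\beta_n\le P^{cn}$.

The sum of $\Lambda$ over all the terms of $\gamma^I$ is now at most $P^{cn}\Theta^{n-1}$. The second bound in \eqref{eq:c} proves the first claim. The first bound in \eqref{eq:c}, with $S(g)=gO/\|O\|_\HS$, gives
\[
\sqrt q\,\|\nabla\tr(O\gamma^I(t))\|_{2q/n}\le P^{cn}\Theta^{n-1}\|O\|_\HS .
\]
If $O$ is off-diagonal, the scalar case of Lemma \ref{lem:conc} gives the second claim.
\end{proof}

\subsection{From Gaussian moments to quantum moments}
A \emph{letter} of order $n\ge1$ is an operator $\Gamma^{(n)}_s(O)$ with $s\in[0,T]$, or its adjoint. A \emph{word} $w$ is a product of letters, and its order $|w|$ is the sum of their orders. The empty word is the identity.

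\begin{prop}\label{prop:words}
If $c_2$ is large enough, every word with $|w|\le M$ whose observables have trace norm at most $1$ satisfies
\begin{equation}\label{eq:words}
\|w\Omega\|\le2N^{1/4}\eta^{|w|}.
\end{equation}
For $O$ off-diagonal, $1\le n\le P$ and $t\le T$,
\begin{equation}\label{eq:fine}
\|\Gamma^{(n)}_t(O)\Omega\|\le P^c\mu^{-1/2}\eta^{n-1}\|O\|_\HS .
\end{equation}
\end{prop}

\begin{proof}
\step1 \emph{Poissonization.}
A word is a noncommutative polynomial in $\xi$, so it makes sense for any number of particles, with $\mu$ and $f$ kept fixed. Let $\langle\cdot\rangle$ be the expectation for independent particles in the state $L^{-d}f$, their number being Poisson with mean $N$. This number equals $N$ with probability at least $1/(3\sqrt N)$. Therefore
\begin{equation}\label{eq:depoi}
\langle\Omega,w\Omega\rangle\le3\sqrt N\,\langle w\rangle\quad\text{for words of the form }w=w'^*w'.
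\end{equation}
The factorial moments of the Poisson law are the powers of $N$. Grouping the factors which act on the same particle, we get
\begin{equation}\label{eq:poi}
\Big\langle\prod_{a\in\mathcal A}\xi(O_a)\Big\rangle=\sum_\pi\prod_{\mathcal B\in\pi}\mu^{1-|\mathcal B|}\tr\Big(f\prod_{a\in\mathcal B}O_a\Big).
\end{equation}
Here $\pi$ runs over the partitions of $\mathcal A$ without singletons, and all operator products are in increasing order.

\step2 \emph{Choice of the Gaussian data.}
Fix a word $w$ of order $1\le n\le2M$, an integer $q\in[2M,4M]$ and $z\in\mathbb C$ with $|z|\le1$. Fourier expansion on $\mathbb Z/2n\mathbb Z$ and the usual bound on the Dirichlet kernel give
\[
\ind_{a<b}=\sum_{l=1}^{2n}\tau_l^2\,e^{i\pi l(b-a)/n}\quad(1\le a,b\le n),\qquad\sum_l|\tau_l|^2\le C\log(2n),
\]
with $\tau_l\in\mathbb C$. Let $G_0,\dots,G_{2n}:\mathbb C^q\to\h$ have independent circular complex Gaussian entries of variance $1/q$. Put
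\[
u_a=f^{1/2}G_0+z\sum_l\tau_le^{-i\pi la/n}G_l,\qquad\tilde u_a=f^{1/2}G_0+\sum_l\bar\tau_le^{-i\pi la/n}G_l,\qquad\nu=z/q .
\]
These data satisfy the hypotheses of Section \ref{sec:gauss}, and $\E\,u_a\tilde u_b^*=C_{ab}:=f+z\ind_{a<b}$. Wick's formula gives
\begin{equation}\label{eq:wick}
\E\prod_{a\in\mathcal A}\tr(O_a\zeta_a)=\sum_\pi\prod_{(a_1\cdots a_m)\in\pi}q^{1-m}\tr\big(O_{a_1}C_{a_1a_2}O_{a_2}\cdots O_{a_m}C_{a_ma_1}\big).
\end{equation}
Now $\pi$ runs over the permutations of $\mathcal A$ without fixed points, and the product is over their cycles. A cycle of length $m$ has at most $m-1$ ascents, with equality only for the increasing cycle. Its factor is thus a polynomial of degree at most $m-1$ in $z$. The coefficient of $z^{m-1}$ vanishes unless the cycle is increasing, and it then equals $q^{1-m}\tr(f\prod_aO_a)$. In other words, the part of \eqref{eq:wick} which depends only on $z/q$ is \eqref{eq:poi}, with $z/q$ in place of $1/\mu$.

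\step3 \emph{Interpolation.}
Split $[1,n]$ into consecutive intervals, one for each letter of $w$, with lengths equal to the orders of the letters. Replace a letter $\Gamma_s^{(|I|)}(O)$ by $\tr(O(s)\gamma^I(s))$. Replace an adjoint letter by the complex conjugate of the same expression, computed with $\bar\nu$ and with the data $\zeta_a^*=\tilde u_au_a^*-f$, $a\in I$, listed in decreasing order. Proposition \ref{prop:gauss} applies to these data as well.

Let $\Pi(q,z)$ be the expectation of the resulting product. By \eqref{eq:dict}, \eqref{eq:poi} and \eqref{eq:wick},
\[
\Pi(q,z)=\sum_{n/2\le j\le n}\ \sum_{0\le l\le j}\pi_{jl}\,q^{-j}z^l,\qquad\langle w\rangle=\sum_{n/2\le j\le n}\pi_{jj}\,\mu^{-j},
\]
with coefficients $\pi_{jl}$ independent of $q$ and $z$. The restriction $j\ge n/2$ holds because every cycle has length at least two. Lemma \ref{lem:interp} and $2M\le\mu$ yield
\begin{equation}\label{eq:transfer}
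|\langle w\rangle|\le(CM/\mu)^{n/2}\sup_{q,z}|\Pi(q,z)| .
\end{equation}

If the observables have trace norm at most $1$, Proposition \ref{prop:gauss} and H\"older's inequality give $|\Pi|\le(P^c\Theta)^n$. Applying \eqref{eq:transfer} and \eqref{eq:depoi} to $w^*w$ proves \eqref{eq:words}.

For \eqref{eq:fine}, let $w=\Gamma_t^{(n)}(O)$ with $n\le P$. The word $(w^*w)^P$ has order $2Pn\le2M$. We use Jensen's inequality, then \eqref{eq:depoi}, \eqref{eq:transfer} and the second part of Proposition \ref{prop:gauss} with $\alpha=2P$:
\[
\|w\Omega\|\le\big(3\sqrt N\,\langle(w^*w)^P\rangle\big)^{\frac1{2P}}\le2\,(CM/\mu)^{n/2}P^{cn}\Theta^{n-1}\sqrt{P/M}\,\|O\|_\HS .
\]
This implies \eqref{eq:fine}.
\end{proof}

\section{Stability of the expansion}\label{sec:stab}

\subsection{A dynamics with bounded field}
The multiplier $Z_{xy}$ can be as large as $L^d$, which is too much for a Gr\"onwall argument. We therefore set $\bar\varrho_x=\min(\varrho_x,2)$ and define, on $\h^{\otimes N}$,
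\[
\mathcal E^\flat(\varrho)=\mathcal E(\bar\varrho),\qquad H^\flat=\sum_j(h_0)_j+\mathcal E^\flat,\qquad\Gamma^\flat_t(O)=e^{itH^\flat}\Gamma(O)e^{-itH^\flat}.
\]
We also write $\Omega_t=e^{-itH^\flat}\Omega$ and $\Delta^m_t=\Gamma^\flat_t-\sum_{0\le n<m}\Gamma^{(n)}_t$.

\begin{prop}\label{prop:stab}
If $c_1$ is large enough, then for $t\le T$ and $x,y\in\mathbb X$,
\[
\|\Delta^M_t(E_{xy})\Omega\|+\|\ind_{\varrho_x>3/2}\,\Omega_t\|\le2^{-M}.
\]
\end{prop}

\begin{proof}
In this proof, words are built from the letters $\Gamma^{(n)}_s(E_{x'y'})$. Put $\varrho_x(t)=\Gamma_t^\flat(E_{xx})$ and $\chi_x(t)=\ind_{\varrho_x(t)>3/2}$. Define
\[
\mathfrak e(t)=\sup8^{|w|}\|\Delta_t^{M-|w|}(E_{xy})w\Omega\|,\qquad\mathfrak b(t)=\sup8^{|w|}\|\chi_x(t)\varrho_x(t)w\Omega\| ,
\]
where the suprema are over $x,y$ and over words with $0\le|w|<M$. Both are finite.

\step1 \emph{Large densities.}
We have $|\Gamma^{(0)}(E_{xy})|\le L^d/D\le1$ and $\|\chi_xw\Omega\|\le\frac23\,8^{-|w|}\mathfrak b$. In the definition of $\mathfrak b$ we insert
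\[
\varrho_x(t)=\sum_{0\le j<m}\Gamma_t^{(j)}(E_{xx})+\Delta_t^m(E_{xx}),\qquad m=M-|w| .
\]
This gives $\mathfrak b\le\frac23\sum_{j\ge0}8^{-j}\,\mathfrak b+\mathfrak e=\frac{16}{21}\mathfrak b+\mathfrak e$. Hence $\mathfrak b\le5\mathfrak e$.

\step2 \emph{The truncated multiplier.}
Define $Z^\flat_{xy}$ by the first line of \eqref{eq:Z}, with $\mathcal E^\flat$ in place of $\mathcal E$. Then $[\mathcal E^\flat,\Gamma(E_{xy})]=Z^\flat_{xy}\Gamma(E_{xy})$. Both $Z^\flat_{xy}(\varrho)$ and $Z_{xy}(\bar\varrho)$ are bounded by $C\|U\|_{\ell^1}$, and they coincide when $\varrho_x,\varrho_y\le3/2$. It follows that
\begin{equation}\label{eq:Zflat}
|Z^\flat_{xy}|\le P^c,\qquad|Z^\flat_{xy}-Z_{xy}|\le\sum_zb_z\,\varrho_z\ind_{\varrho_z>3/2},\qquad\sum_zb_z\le P^c,
\end{equation}
with $b_z=|U(x-z)|+|U(y-z)|+C\|U\|_{\ell^1}\ind_{z\in\{x,y\}}$. All these operators commute, so \eqref{eq:Zflat} also bounds their action on any vector.

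\step3 \emph{Gr\"onwall estimate.}
From now on $Z^\flat_{xy}$ and $Z_{xy}$ are evaluated at $\varrho(t)$. Subtracting \eqref{eq:hier} from the Heisenberg equation gives
\begin{gather*}
\partial_t\Delta^m_t(E_{xy})=\Delta^m_t(i[h_0,E_{xy}])+i\mathcal R^m_{xy},\\
\mathcal R^m_{xy}=Z^\flat_{xy}\Delta_t^m(E_{xy})+\sum_{0\le n<m}\Big(Z^\flat_{xy}-\sum_{1\le j<m-n}Z_{xy}^{(j)}\Big)\Gamma_t^{(n)}(E_{xy}).
\end{gather*}
Since $\Gamma^{(0)}(E_{zz})$ does not depend on $z$, the bracket equals
\[
(Z^\flat_{xy}-Z_{xy})+\sum_z\big(U(x-z)-U(y-z)\big)\Delta_t^{m-n}(E_{zz})+\ind_{m-n\le2}\frac{U(x-y)-U(0)}\mu .
\]
Let $|w|=M-m$. Then $\Gamma_t^{(n)}(E_{xy})w$ is a word of order $M-(m-n)$, multiplied by a scalar of modulus at most $1$ if $n=0$. We bound the three parts of the bracket by means of $\mathfrak b$, $\mathfrak e$ and \eqref{eq:words} respectively. As $\eta\le1/32$, we obtain
\[
8^{|w|}\|\mathcal R^m_{xy}w\Omega\|\le P^c\sum_{n\ge0}8^{-n}(\mathfrak e+\mathfrak b)+CN^{1/4}8^M\eta^{M-2}\le P^c\big(\mathfrak e+N4^{-M}\big).
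\]
At time zero, $\Delta^m_0=0$ for $m\ge2$ and $\Delta^1_0=\Gamma_0^{(1)}$. Thus $\mathfrak e(0)\le N4^{-M}$, by \eqref{eq:words} again.

It remains to control the free flow. In one coordinate, $e^{itp^2/2}$ is a function on $\mathbb Z/n_0\mathbb Z$ of modulus one, with increments at most $CtR^2/n_0$. The increment from $R$ to $-R$ is zero. By Parseval and Cauchy--Schwarz, its Fourier coefficients have $\ell^1$ norm at most $C(1+tR^2)$. Therefore $|E_{xy}(t)|_1\le C(1+tR^2)^{2d}\le P^ce^t$.

Duhamel's formula now gives
\[
\mathfrak e(t)\le P^ce^tN4^{-M}+P^c\int_0^te^{t-s}\mathfrak e(s)\ud s .
\]
Since $N\le e^P$, we deduce $6\,\mathfrak e(t)\le e^{P^cT}4^{-M}$, where $c$ does not depend on $c_1$ or $c_2$. For $c_1\ge c+1$ the right side is at most $2^{-M}$. We conclude by taking the empty word and using Step 1.
\end{proof}

Combining this proposition with \eqref{eq:words} and $\|O\|_{\tr}\le|O|_1\le D\|O\|_\HS$, we get
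\begin{equation}\label{eq:rem}
\|\Delta^{P+1}_t(O)\Omega\|\le\mu^C2^{-P}\|O\|_\HS\qquad(t\le T).
\end{equation}

\subsection{Removal of the cutoffs}
Let $H_{\rm int}$ be the interaction part of $H_N$.

\begin{prop}\label{prop:cut}
There is a real constant $E_N$ such that the vectors
\[
(H_{\rm int}-E_N-\mathcal E)\Omega_t\qquad\text{and}\qquad e^{-it(H_N-E_N)}\Omega-\Omega_t
\]
are negligible, uniformly for $t\le T$.
\end{prop}

\begin{proof}
We claim that $\Gamma^{(n)}_t(O)\Omega=0$ whenever $O|p\rangle=0$ for all $|p|\le(n+1)P$. For $n=0$, and for the initial value $\xi(O)\Omega$, this holds because $f$ is supported in $\{|p|\le P\}$. The condition on $O$ is preserved by the free flow. It implies that $[e_{-k},O]$ and $\mathcal DO$ annihilate $|p\rangle$ for $|p|\le nP$. These observables occur in the rightmost factors of \eqref{eq:hierF}, so the claim follows by induction from Duhamel's formula.

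Apply the claim to $O=\ind_{|p|_\infty>R-P}$ and $n\le P$. By \eqref{eq:rem}, $\mu\Gamma(O)\Omega_t$ is negligible. Up to a negligible vector, all momenta in $\Omega_t$ therefore satisfy $|p_j|_\infty\le R-P$. On such vectors $(e_k)_j(e_{-k})_l=e^{ik\cdot(x_j-x_l)}$ for $j\ne l$ and $k\in\mathbb K$. The mode $k=0$ of $H_{\rm int}$ and the terms $j=l$ of $\mathcal E$ are constants, and the modes $|k|>P$ are negligible. All these operators have norm at most $\mu^C$. This proves the first assertion.

The vector $(\mathcal E-\mathcal E^\flat)\Omega_t$ is negligible by the second bound in Proposition \ref{prop:stab}. Hence so is $(H_N-E_N-H^\flat)\Omega_t$. Duhamel's formula and unitarity give the second assertion.
\end{proof}

\section{Identification of the collision operator}\label{sec:coll}

\begin{proof}[Proof of Theorem \ref{thm}]
We prove \eqref{eq:goal}.

\step1 \emph{Reduction to the linearized fluctuations.}
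By exchangeability, $\partial_t\langle\Phi_N,\psi\rangle$ is the expectation of $N^{-1}i[H_{\rm int},\sum_j\psi(p_j)]$. Proposition \ref{prop:cut} allows us to replace the state by $\Omega_t$ and $H_{\rm int}$ by $\mathcal E$. Using $[\Gamma(O),\Gamma(O')]=\mu^{-1}\Gamma([O,O'])$, we find
\[
\mu\frac{\ud}{\ud t}\langle\Phi_N,\psi\rangle=\frac\mu{L^{2d}}\sum_{k\in\mathbb K}\V(k)\,\Re\big\langle\Gamma^\flat_t(e_k)\Omega,\Gamma^\flat_t(i[e_k,\psi])\Omega\big\rangle+O(\mu^{-\infty}).
\]
The two observables are off-diagonal, with Hilbert--Schmidt norm at most $P^cL^{d/2}$. For either of them $\Gamma^{(0)}(O)=0$, and \eqref{eq:fine} and \eqref{eq:rem} give
\[
\|\Gamma^{(1)}_t(O)\Omega\|\le P^c\sqrt{L^d/\mu},\qquad\|(\Gamma_t^\flat-\Gamma^{(1)}_t)(O)\Omega\|\le P^c\eta\sqrt{L^d/\mu}.
\]
We can thus replace $\Gamma^\flat$ by $\Gamma^{(1)}$, at the cost of an error $P^c\eta$.

By \eqref{eq:hierF}, $\Gamma_t^{(1)}(e_ka_0(p))=\xi(e_ka^L_t(p))$, where for $|p|\le2P$
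\begin{equation}\label{eq:at}
\begin{split}
a^L_t(p)&=e^{it\omega_k(p)}\Big(a_0(p)+i\V(k)\int_0^te^{-is\omega_k(p)}g^L(s)\ud s\Big),\\
(1+K^L_k*)g^L(t)&=L^{-d}\sum_p\big(f(p)-f(p+k)\big)a_0(p)e^{it\omega_k(p)}.
\end{split}
\end{equation}
We keep the letter $a$ for the datum $a_0=1$. We use the letter $b$ for the datum $b_0=i\psi_k$, where $\psi_k=\psi-\psi(\cdot+k)$, which corresponds to $i[e_k,\psi]$. The particles are independent and $k\neq0$, so $\langle\xi(e_ka)\Omega,\xi(e_kb)\Omega\rangle=\mu^{-1}\sum_pf\bar ab$. Hence
\begin{equation}\label{eq:JL}
\mu\frac{\ud}{\ud t}\langle\Phi_N,\psi\rangle=\frac1{L^{2d}}\sum_{k\in\mathbb K}\V(k)\,\Re\sum_pf(p)\overline{a^L_t(p)}\,b^L_t(p)+O(P^c\eta).
\end{equation}

\step2 \emph{The large box limit.}
Define $a_t(v)$, $b_t(v)$ and $g$ by \eqref{eq:at}, with $K_k$, $\Phi_0$ and $\int\mathrm dv$ in place of $K_k^L$, $f$ and $L^{-d}\sum_p$. Put
\[
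\mathcal J(t,k)=\V(k)\,\Re\int\Phi_0\,\bar a_tb_t\ud v .
\]
Suppose that $|k|\le\frac12L^{\delta/2}$. Lemma \ref{lem:resp} and \eqref{eq:Poisson} give $\|g^L-g\|_{L^2(0,T)}=O(L^{-\infty})$. After inserting \eqref{eq:at}, the sum over $p$ in \eqref{eq:JL} consists of time integrals of sums of the form \eqref{eq:Poisson}. It can therefore be replaced by the corresponding integral, with an error $O(L^{-\infty})$.

For all $k$, the discrete and continuous solutions are bounded by $CT$, by Lemma \ref{lem:resp}. The modes with $|k|>\min(P,\frac12L^{\delta/2})$ thus contribute $O(L^{-\infty})$. The main term of \eqref{eq:JL} equals
\[
L^{-d}\sum_{k\in\mathbb Z_L^d\setminus\{0\}}\mathcal J(t,k)+O(L^{-\infty}).
\]

\step3 \emph{The large time limit.}
All the $W^{j,1}$ norms of $(\Phi_0-\Phi_0(\cdot+k))a_0$ are $O(|k|)$, and likewise for $b_0$. Hence the source $g_0=(1+K_k*)g$ satisfies $|g_0(t)|\le C|k|\langle tk\rangle^{-\infty}$, as does $K_k$. With $\tau(t)=|k|t$ we have
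\[
(1+K_k*)(\tau^jg)=\tau^jg_0-\sum_{l=1}^j\binom jl(\tau^lK_k)*(\tau^{j-l}g).
\]
By Lemma \ref{lem:resp} and induction, $\|\tau^jg\|_{L^2(\mathbb R_+)}\le C_j|k|^{1/2}$. Cauchy--Schwarz then gives $\int_t^\infty|g|\le C\langle tk\rangle^{-\infty}$.

It follows that $e^{-it\omega_k}a_t$ and $e^{-it\omega_k}b_t$ are bounded, and converge uniformly to limits $a_\infty$ and $b_\infty$. Moreover
\[
L^{-d}\sum_{k\neq0}|\mathcal J(t,k)-\mathcal J(\infty,k)|\le CL^{-d}\sum_{k\neq0}|\V(k)|\langle tk\rangle^{-d-1}\le C(1+t)^{-d}.
\]
To compute the limits, define
\begin{align*}
\mathbf H_k[h](v)&=\int\frac{(\Phi_0(v')-\Phi_0(v'+k))h(v')}{k\cdot(v-v')-i0}\ud v'\\
&=i\int_0^\infty\!\!\int e^{is\frac k{|k|}\cdot(v'-v)}\,\frac{\Phi_0(v')-\Phi_0(v'+k)}{|k|}\,h(v')\ud v'\ud s .
\end{align*}
Write $\e=\e(k,\omega_k(v))=1-\V(k)\mathbf H_k[1](v)$. The Laplace transform of the Volterra equation gives
\[
a_\infty=\frac1\e,\qquad b_\infty=i\Big(\psi_k+\frac{\V(k)}\e\mathbf H_k[\psi_k]\Big).
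\]
For $h\in\{1,\psi_k\}$, the second formula for $\mathbf H_k$ shows that $|\mathbf H_k[h]|\le C$ and $|\nabla_k(\mathbf H_k[h])|\le C\langle v\rangle/|k|$. With the Penrose condition we get
\[
|\mathcal J(\infty,k)|+|k||\nabla_k\mathcal J(\infty,k)|\le C\langle k\rangle^{-\infty}.
\]
Since $d\ge2$, the Riemann sum $L^{-d}\sum_{k\ne0}\mathcal J(\infty,k)$ differs from $(2\pi)^{-d}\int\mathcal J(\infty,k)\ud k$ by at most $C/L\le C/(1+t)$.

\step4 \emph{The collision kernel.}
By the Sokhotski--Plemelj formula,
\begin{align*}
\Re(\bar a_\infty b_\infty)(v)&=\frac{\V(k)}{|\e|^2}\big(\psi_k\,\Im\mathbf H_k[1]-\Im\mathbf H_k[\psi_k]\big)(v)\\
&=\frac{\pi\V(k)}{|\e|^2}\int\big(\Phi_0(v')-\Phi_0(v'+k)\big)\big(\psi_k(v)-\psi_k(v')\big)\delta_{k\cdot(v-v')}\ud v' .
\end{align*}
We integrate against $\V(k)\Phi_0(v)$. The term containing $\Phi_0(v)\Phi_0(v')$ vanishes by antisymmetry, because $\e$ depends on $v$ only through $k\cdot v$. In the other term we set $v_1=v$ and $v_2=v'+k$:
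\begin{multline*}
\mathcal J(\infty,k)=\pi\iint\frac{\V(k)^2\,\delta_{k\cdot(v_2-v_1-k)}}{|\e(k,\omega_k(v_1))|^2}\,\Phi_0(v_1)\Phi_0(v_2)\\
\times\big(\psi(v_1+k)+\psi(v_2-k)-\psi(v_1)-\psi(v_2)\big)\ud v_1\ud v_2 .
\end{multline*}
As $K_{-k}=\overline{K_k}$, we have $|\e(-k,-\omega)|=|\e(k,\omega)|$ for real $\omega$. The kernel is therefore invariant under $(v_1,v_2,k)\mapsto(v_2,v_1,-k)$ and under $(v_1,v_2,k)\mapsto(v_1+k,v_2-k,-k)$. These two changes of variables give
\[
\int\mathcal J(\infty,k)\frac{\ud k}{(2\pi)^d}=\int\psi\,Q^1_{LB}(\Phi_0).
\]
This proves \eqref{eq:goal}, and the theorem follows.
\end{proof}

\appendix
\section{Two auxiliary inequalities}

\begin{lemma}\label{lem:conc}
Let $\mathsf T$ be a linear map from a Hilbert space $\mathcal H$ to the $d_1\times d_2$ matrices. Suppose that $\|\mathsf T(g)\|_\op\le\|g\|$, and that $\sum_j\mathsf T(g_j)^*\mathsf T(g_j)\le v$ and $\sum_j\mathsf T(g_j)\mathsf T(g_j)^*\le v$ for an orthonormal basis $(g_j)$. Let $Y$ be a centred $\mathcal H$-valued polynomial in a standard Gaussian vector $G$. Then for $\alpha\ge2$,
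\[
\big\|\|\mathsf T(Y)\|_\op\big\|_{L^\alpha}\le C\big(\sqrt{v\log(d_1+d_2)}+\sqrt\alpha\big)\|\nabla Y\|_\alpha ,
\]
with a universal constant $C$.
\end{lemma}

\begin{proof}
We may suppose that $\mathcal H$ has finite dimension. The Maurey--Pisier inequality \cite[Theorem 2.2]{P} states that
\[
\E\Psi(Y-\E Y)\le\E\Psi\big(\tfrac\pi2\,\mathrm dY(G)G'\big)
\]
for every convex function $\Psi$, where $G'$ is an independent copy of $G$. We take $\Psi=\|\mathsf T(\cdot)\|_\op^\alpha$. Given $G$, the vector $\mathrm dY(G)G'$ is Gaussian in the real Hilbert space $\mathcal H$, with covariance at most $|\nabla Y|^2$. We add an independent Gaussian vector and use Jensen's inequality. This replaces it by $|\nabla Y|G''$, with $G''$ standard in $\mathcal H$ and independent of $G$.

The bound on matrix Gaussian series \cite[Theorem 4.1.1]{T} states that, for independent standard Gaussians $X_j$,
\[
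\E\Big\|\sum_jX_jA_j\Big\|_\op\le\Big(2\log(d_1+d_2)\max\Big\{\Big\|\sum_jA_jA_j^*\Big\|_\op,\Big\|\sum_jA_j^*A_j\Big\|_\op\Big\}\Big)^{1/2}.
\]
With the real basis $(g_j,ig_j)$ it gives $\E\|\mathsf T(G'')\|_\op\le2\sqrt{v\log(d_1+d_2)}$. The function $\|\mathsf T(\cdot)\|_\op$ is $1$-Lipschitz. By Gaussian concentration, its $L^\alpha$ norm exceeds its mean by at most $C\sqrt\alpha$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $1\le n\le q_0$ be integers. Suppose that $\Pi(q,z)=\sum_{0\le l\le j\le n}\pi_{jl}q^{-j}z^l$ has modulus at most $B$ for all $|z|\le1$ and all integers $q\in[q_0,2q_0]$. Then $|\pi_{jl}|\le(24e)^nq_0^jB$.
\end{lemma}

\begin{proof}
Consider the polynomial $x^n\Pi(q_0x,z)=\sum\pi_{jl}q_0^{-j}x^{n-j}z^l$. It is bounded by $2^nB$ at the nodes $x_a=1+a\lfloor q_0/n\rfloor/q_0$, $0\le a\le n$. These lie in $[1,2]$ and have spacing at least $1/(2n)$. For $|x|,|z|\le1$, Lagrange's formula bounds the polynomial by
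\[
2^nB\sum_{a=0}^n\frac{3^n(2n)^n}{a!\,(n-a)!}=\frac{(24n)^n}{n!}B\le(24e)^nB .
\]
Cauchy's inequalities on the unit bidisc give the result.
\end{proof}

\end{document}
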